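\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmno}{Theorem}
\theoremstyle{remark}
\newtheorem*{remno}{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\T}{\mathbb T}\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
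\newcommand{\ut}{{\underline t}}\newcommand{\rb}{{\overline\rho}}
\newcommand{\tp}[1]{{}^t\!#1}\newcommand{\av}{\mathrm{av}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\rk}{rank}

\begin{document}
\title[$p$-adic $L$-functions on big Siegel-ordinary families]{The standard $p$-adic $L$-function on the big Siegel-ordinary family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the standard $p$-adic $L$-function of Siegel modular forms of genus $n$ from Hida families, which have at most $n$ variables, to the whole Siegel-ordinary Hecke algebra of an absolutely irreducible residual representation, which has $n(n+1)/2$. The extension is a section of a coherent sheaf, and it becomes a function on a finite cover. Up to this cover, this gives the $p$-adic $L$-function predicted by Fukaya--Kato and Loeffler on a family in which a local Galois representation of arbitrary rank varies freely. The main step is a finiteness theorem over the Hecke algebra for modules over the Iwasawa algebra of $\GL(n,\Z_p)$.
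\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The $p$-adic $L$-function of an ordinary modular form varies analytically along its Hida family, and this is what allowed Greenberg and Stevens \cite{GS} to compute its derivative at a trivial zero. In a Hida family the local Galois representation at $p$ has a flag whose graded pieces move only by twists. The conjectures of Coates--Perrin-Riou and Panchishkin \cite{Coa,Pan} require much less, namely one local subrepresentation. Greenberg \cite{Gre} and Fukaya--Kato \cite{FK} predict a $p$-adic $L$-function on every family that carries such a subrepresentation.

Loeffler \cite{Loe} drew the automorphic conclusion: a $p$-adic $L$-function should extend to a \emph{big} parabolic eigenvariety, on which the graded pieces deform freely. This is known for Rankin--Selberg products and some related cases \cite{Loe,HL}, and Nakamura proved the analogue for Kato's zeta elements \cite{Nak}. In these works the freely moving pieces have rank two. The proofs use the duality between modular forms and Hecke operators, or the $p$-adic Langlands correspondence for $\GL(2,\Q_p)$. Neither is available in higher rank.

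We treat the standard $L$-function of $\Sp(2n)$, for which the free piece has rank $n$. Fix $n\geq2$, an odd prime $p$, a tame level $N\geq 3$ prime to $p$, and a $p$-adic field $F$ with ring of integers $\cO$ and residue field $\FF$. Let $\rb:G_\Q\to\GL(2n+1,\FF)$ be absolutely irreducible. Let $\cA$ be the set, assumed nonempty, of cuspidal automorphic representations $\pi$ of $\Sp(2n,\mathbb A)$ such that
\begin{itemize}
\item $\pi_\infty$ is a holomorphic discrete series, of any weight $\ut=(t_1\geq\dots\geq t_n)$ with $t_n\geq n+1$;
\item $\pi$ has tame principal level $N$, and its Galois representation lifts $\rb$;
\item $\pi$ is \emph{Siegel-ordinary}: the operator $U_p$ attached to $\mathrm{diag}(pI_n,p^{-1}I_n)$ has a unit eigenvalue on $\pi$, at some level at $p$.
\end{itemize}
The ordinary part of the Jacquet module of $\pi_p$ is then an irreducible representation $\sigma_\pi$ of $\GL(n,\Q_p)$. It may be supercuspidal, of any conductor. The \emph{big Siegel-ordinary Hecke algebra} $\T$ is the closure in $\prod_{\pi\in\cA}\overline\Z_p$ of the $\cO$-algebra generated by the Hecke operators away from $Np$. Each $\pi$ gives a point $x_\pi:\T\to\overline\Z_p$.

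Let $\phi$ be a Dirichlet character of conductor dividing $N$ with $\phi^2\neq1$. A character $\kappa(x)=x^k\chi(x)$ of $\Z_p^\times$, with $\chi$ of finite order, is \emph{critical} for $\pi$ if $n+1\leq k\leq t_n$ and $\kappa(-1)=\phi(-1)$. For such $\kappa$ put $s_0=n+1-k$ and
\[
L^*(\pi,\kappa)=\gamma_p(s_0,\sigma_\pi\otimes\phi_p\chi_p)^{-1}\,E_\infty(s_0,\pi\times\phi\chi)\,L^{Np\infty}(s_0,\pi\times\phi\chi).
\]
Here $\gamma_p$ is the Godement--Jacquet factor, and $E_\infty(s,\pi\times\xi)=\prod_{j}e^{-(s+t_j-j)\pi\sqrt{-1}/2}\Gamma_{\mathbb C}(s+t_j-j)$.

\begin{thmno}[Theorem \ref{thm:main}]\leavevmode
\begin{enumerate}
\item[(i)] The algebra $\T$ is finite and torsion free over a power series ring over $\cO$ in $n(n+1)/2$ variables.
\item[(ii)] There are a \emph{finitely generated} $\T$-module $\Omega$, an $\Omega$-valued measure $\cL$ on $\Z_p^\times$, and $x_\pi$-linear maps $s_\pi:\Omega\to\Qb$, such that
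\[ s_\pi\Big(\int_{\Z_p^\times}\kappa\,d\cL\Big)=L^*(\pi,\kappa) \]
for every $\pi\in\cA$ and every $\kappa$ critical for $\pi$.
\item[(iii)] There are a finite reduced $\T$-algebra $A\supset\T$, an $A$-valued measure $\cL_A$ on $\Z_p^\times$, and a non-zero-divisor $h\in\T$ with the following property. Each $\pi\in\cA$ with $\sigma_\pi$ generic gives a point $\tilde x_\pi$ of $A$ above $x_\pi$, and
\[ \tilde x_\pi\Big(\int_{\Z_p^\times}\kappa\,d\cL_A\Big)=C_\pi\,L^*(\pi,\kappa) \]
for every critical $\kappa$. The constant $C_\pi$ is independent of $\kappa$, and is nonzero if $x_\pi(h)\neq0$.
\end{enumerate}
\end{thmno}

The Petersson period is part of $s_\pi$, and the content of (ii) is the finite generation. It has a formulation with no periods. There are finitely many characters $\kappa_i$, with $k=n+1$, such that each $\kappa$ satisfies a relation
\[ L^*(\pi,\kappa)=\sum_i x_\pi(a_i)\,L^*(\pi,\kappa_i),\qquad a_i\in\T\otimes_\cO\Qb, \]
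simultaneously for all $\pi\in\cA$ for which $\kappa$ is critical. One consequence is that the number of zeros of the $p$-adic $L$-function of $\pi$, and in particular the order of its trivial zero, is bounded independently of the weight and of the ramification of $\pi$ at $p$ (Corollary \ref{cor:zeros}).

The closest earlier results are those of Liu \cite{Liu1} and Liu--Rosso \cite{LR}. For a parabolic $P\subset\GL(n)$ they construct the standard $p$-adic $L$-function on $P$-ordinary families, with one variable for each block of $P$. Marcil \cite{Mar} allows ramified types for unitary groups, again with one variable for each block. The $P$-ordinary forms lifting $\rb$ belong to $\cA$ for every $P$, and at these forms $L^*(\pi,\kappa)$ is the quantity interpolated in \cite{LR}. By (i), their families are nowhere dense in $\operatorname{Spec}\T$.

\begin{remno}
The conjecture in \cite[\S2]{Loe} asks for a meromorphic function on the family itself. This amounts to saying that $\Omega$ has generic rank one, or that the cover in (iii) is generically trivial. We do not prove this. Nor do we identify $\T$ with a deformation ring.
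\end{remno}

We now describe the proof. At full Igusa level, the doubling method produces pairings with values in a module $M$ over the noncommutative Iwasawa algebra of $\GL(n,\Z_p)$. In Hida theory the analogous module is finite over the Hecke algebra, and the construction ends there. Here $M$ has dimension $n^2+1$, so it is far from finite over $\T$. The pairings are scalar at each classical point, and one needs a reason for these scalars to be algebraic functions on $\operatorname{Spec}\T$.

Theorem \ref{thm:finite} supplies the reason. Put $\nu=n(n-1)/2$. The truncations of $M$ have $O(i^\nu)$ generators over $\T$, and each classical point with $\sigma_\pi$ generic accounts for a fixed proportion of them. Suitable minors of a presentation therefore vanish to very high order at the classical points. The uniform bound on symbolic powers of Ma and Schwede \cite{MS} then extracts one equation of bounded degree, as in the Waldschmidt--Skoda bound for hypersurfaces through a finite set.

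The count of generators is a bound on a Gelfand--Kirillov dimension, of the kind studied in \cite{GN,DPS}. For us it is a tool, and we include a proof for lack of a reference. The idea of computing symbols of Casimir operators at special radii is due to Sorgdrager \cite{Sor}, who treats $\GL(2)$. Our treatment of nilpotent pencils imitates Ginzburg's proof that the global nilpotent cone is isotropic \cite{Gin}. We also borrow an argument of Anderson \cite{And} in \S\ref{sec:igusa} and one of Emerton--Pa\v sk\=unas \cite{EP} in \S\ref{sec:omega}.

\subsubsection*{Notation}
We fix $\Qb\cong\mathbb C$, and assume that $F$ contains $\mu_N$ and the values of $\phi$. Let $\varpi$ be a uniformizer of $\cO$. We follow the conventions of \cite{LR} for Dirichlet characters and for the additive character $\mathbf e_p$; in particular $\chi_p|_{\Z_p^\times}=\chi^{-1}$. Put
\[ d=\tfrac{n(n+1)}2,\quad \nu=\tfrac{n(n-1)}2,\quad H=\GL(n,\Z_p),\quad K_l=1+p^l\Mat_n(\Z_p),\quad K=K_2 . \]
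Let $\Lambda=\Z_p[[K]]$, with maximal ideal $\fn$. In $\Sp(2n)$ we write
\[ m(a)=\begin{pmatrix}a&0\\0&\tp a^{-1}\end{pmatrix},\qquad n^+(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad n^-(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}. \]
Let $U^\pm=n^\pm(\Sym(n,\Z_p))$, and let $\av^\pm$ denote averaging over $U^\pm$. The group $\Gamma_1(p^l)$ consists of the matrices congruent modulo $p^l$ to an element of $U^+$. All weights $\ut$ are dominant with $t_n\geq n+1$, and $V_\ut$ is the representation of $\GL(n)$ of highest weight $\ut$.

\section{Hida theory at full Igusa level}

In this section we take the ordinary part for the single operator $U_p$ and keep the whole action of $H$. We impose no vanishing condition along the boundary.

\subsection{The ordinary projector}\label{sec:igusa}
Let $\mathcal T_{m,l}$ be the full Igusa tower of \cite[\S1.2]{LR}, an \'etale $H/K_l$-cover of the ordinary locus modulo $p^m$. Put $\cV=\varprojlim_m\varinjlim_l H^0(\mathcal T_{m,l},\cO_{\mathcal T_{m,l}})$. We use the following standard facts; see \cite{Hid,Pil}, \cite[\S\S1.8, 1.9, 2.4]{LR} and \cite{Liu2}.
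\begin{enumerate}
\item[(V1)] The $\cO$-module $\cV$ is complete and torsion free, and $\cV/\varpi\subset\bigcup_lB_l$, where $B_l$ is the ring of functions on the $l$-th layer over $\FF$. The $\FF$-algebra $B_l$ is finitely generated, being finite over the affine ordinary locus of the minimal compactification. The tower is irreducible, so the $q$-expansion at infinity is injective on $B_l$.
\item[(V2)] The group $H$, the Hecke operators away from $Np$, and $U_p$ act on $\cV$ and on the $B_l$, and commute with each other. (The correspondence defining $U_p$ involves no flag.) If $p^f\equiv1\bmod N$, then $U_p^f$ sends $\sum a(\beta)q^\beta$ to $\sum a(p^{2f}\beta)q^\beta$.
\item[(V3)] Nearly holomorphic forms of weight $\ut$ and level $\Gamma(N)\cap\Gamma_1(p^l)$ embed Hecke-equivariantly in $\cV\otimes\Qb$. On polynomial $q$-expansions $\sum a(\beta,Y)q^\beta$, one sets $Y=0$ and takes the highest weight component. On forms of scalar weight $j$, an element $a\in H$ acts as $\det(a)^j$ times right translation by $m(a)$.
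\end{enumerate}

\begin{prop}\label{prop:adm}
The limit $e=\lim_jU_p^{j!}$ exists on $\cV$, and $\Hom_\cO(e\cV,\cO)$ is a finitely generated $\Lambda$-module.
\end{prop}
\begin{proof}
Choose $f$ such that $p^f\equiv1\bmod N$ and $Q=p^{2f}$ is a power of $|\FF|$. On $q$-expansions we see that $U_p^f(g^Qg')=g\,U_p^f(g')$ for $g,g'\in B_l$. Fix generators of $B_l$, and let $B^{\leq D}$ be the span of the monomials of degree at most $D$. Each monomial is a $Q$-th power times one of finitely many monomials. Hence $U_p^fB^{\leq D}\subset B^{\leq D/Q+c}$ for a constant $c>0$, and every orbit of $U_p^f$ eventually stays in the finite set $B^{\leq2c}$.

So $U_p$ is locally finite on $\cV/\varpi$, and by d\'evissage on each $\cV/\varpi^m$. Thus $e$ exists. Moreover $(e\cV/\varpi)^{K}\subset eB_2$ is finite, and Nakayama's lemma gives the last assertion.
\end{proof}

\subsection{Jacquet modules}
Let $\pi\in\cA$ have weight $\ut$. Let $j:\pi_p\to J$ be the normalized Jacquet module for the Siegel parabolic, a representation of $\GL(n,\Q_p)$. On $U^+$-fixed vectors $U_p=p^{t_1+\dots+t_n}\av^+\pi_p(m(p))$, so that
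\[ j\circ U_p=u\circ j,\qquad u=p^{\sum_i(t_i-i)}J(pI_n). \]
Let $\sigma_\pi\neq 0$ be the direct summand of $J$ on which the eigenvalues of $u$ are units. The \emph{slope} of a supercuspidal representation of $\GL(a,\Q_p)$ with central character $\omega$ is $v_p(\omega(p))/a$. Twisting by $|\det|$ lowers the slope by one.

\begin{lemma}\label{lem:sigma}
The representation $\sigma_\pi$ is irreducible, and the slopes in its supercuspidal support are at most $n-t_n$.
\end{lemma}
\begin{proof}
Let $\sigma$ be an irreducible quotient of $\sigma_\pi$, so that $\pi_p$ embeds in the representation induced from $\sigma$. By \cite[Theorem 6.1]{Zel}, $\sigma$ embeds in a product $\langle\Delta_1\rangle\times\dots\times\langle\Delta_r\rangle$ for segments $\Delta_i=[\rho_i,\rho_i|\det|^{m_i-1}]$, and we may order the segments by increasing slope of $\rho_i$. The slope $\lambda$ of $\rho_r$ is then the largest slope in the support. Let $b\geq m_r$ be the size of the last block.

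Since $\pi$ is cohomological, the normalized Hecke operator attached to $m(\mathrm{diag}(pI_{n-b},I_b))$ has integral eigenvalues \cite[Lemma 4.4.2]{Eme}. So the central character of the first $r-1$ blocks has valuation at least $-\sum_{i\leq n-b}(t_i-i)$ at $p$. For all $r$ blocks the valuation is $-\sum_{i\leq n}(t_i-i)$. Subtracting,
\[ b\Big(\lambda-\frac{m_r-1}2\Big)\leq-\sum_{i>n-b}(t_i-i)\leq-b\Big(t_n-n+\frac{b-1}2\Big). \]
Hence $\lambda\leq n-t_n<0$. By the geometric lemma, the Jacquet module of the representation induced from $\sigma$ contains $\sigma$ once. In its other constituents a nonempty part of the support is replaced by its contragredient, which increases the valuation of $u$. Therefore $\sigma_\pi=\sigma$.
\end{proof}

In particular $\gamma_p(s,\sigma_\pi\otimes\phi_p\chi_p)^{-1}$ has no pole at $s=n+1-k$ for $k\leq t_n$, so $L^*(\pi,\kappa)$ is defined.

\begin{lemma}\label{lem:smooth}
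Let $\sigma$ be an irreducible smooth representation of $\GL(n,\Q_p)$.
\begin{enumerate}
\item[(i)] If $\sigma$ is generic, then $\dim\sigma^{K_l}\gg p^{l\nu}$ as $l\to\infty$.
\item[(ii)] Let $l\geq1$, and let $\theta\in\Mat_n(\FF_p)$ have irreducible characteristic polynomial. If $\sigma$ contains the character $\psi_\theta(1+p^lx)=\mathbf e_p(\tr(\theta x)/p)$ of $K_l$, then $\sigma$ is supercuspidal.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the local character expansion \cite{How}, in which the regular nilpotent orbit occurs when $\sigma$ is generic \cite{Rod}. For (ii), suppose that $\sigma$ embeds in a representation induced from a proper parabolic. By the Iwasawa decomposition, $\psi_\theta$ is trivial on the intersection of $K_l$ with an $H$-conjugate of the unipotent radical. Then $\theta$ preserves a proper nonzero subspace of $\FF_p^n$, a contradiction.
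\end{proof}

\subsection{The Hecke algebra}\label{sec:hecke}
By Proposition \ref{prop:adm}, the Hecke operators away from $Np$ topologically generate a compact semi-local algebra of endomorphisms of $e\cV$. Let $\cW$ be the direct summand of $e\cV$ belonging to $\rb$, and let $e_\rb:\cV\to\cW$ be the projection. Put $\cW^*=\Hom_\cO(\cW,\cO)$.

\begin{lemma}\label{lem:classical}
The projection $e_\rb$ sends a nearly holomorphic form of weight $\ut$ and level $\Gamma(N)\cap\Gamma_1(p^l)$ to a holomorphic cusp form in $\bigoplus_{\pi\in\cA}\pi$.
\end{lemma}
\begin{proof}
The forms of given weight, level and degree make up a finite dimensional Hecke module, and their polynomial $q$-expansions have bounded denominators \cite{Liu2}. For $f$ as in (V2), $U_p^f$ replaces $a(\beta,Y)$ by $a(p^{2f}\beta,p^{2f}Y)$. So $e$ kills the terms involving $Y$, and its image is holomorphic. Through the Siegel operators, an eigensystem occurring in holomorphic forms modulo cusp forms comes from a cusp form of smaller genus and Dirichlet characters. Its Galois representation is reducible, so it does not lift $\rb$.
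\end{proof}

The Galois representation of $\pi\in\cA$ has Hodge--Tate weights $0$ and $\pm(t_i-i)$ \cite{Art,CH}. By Chebotarev's theorem and \cite[Theorem 2.22]{Che}, these representations come from one representation $G_\Q\to\GL(2n+1,\T)$. Its characteristic polynomials generate $\T$ topologically. Hence $\T$ is a quotient of the universal deformation ring of $\rb$, and so of a ring $\cO[[x_1,\dots,x_g]]$. Let $\fm$ be the maximal ideal of $\T$.

The coefficients of the Sen polynomial are analytic functions on the generic fiber of $\operatorname{Spf}\T$ \cite{Sen,BC}, which is a closed subspace of the open unit polydisc. Lifting them to the polydisc gives convergent series $f_1,\dots,f_n\in F[[x_1,\dots,x_g]]$ such that
\begin{equation}\label{eq:sen}
f_j(x_\pi)=e_j\big((t_1-1)^2,\dots,(t_n-n)^2\big)\qquad(\pi\in\cA),
\end{equation}
where $e_j$ is the $j$-th elementary symmetric polynomial.

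\section{Finiteness over the Hecke algebra}

This section is independent of automorphic forms. In it, $T$ is any complete Noetherian local $\cO$-algebra with residue field $\FF$ and maximal ideal $\fm_T$. Actions of commutative rings on $\Lambda$-modules are by $\Lambda$-endomorphisms.

\subsection{Dimensions of Iwasawa modules}
Let $E_{ab}$ be the standard basis of $\fg=\mathfrak{gl}_n$, and put $b_{ab}=\exp(p^2E_{ab})-1\in\Lambda$. As $[K,K]\subset K^{p^2}$, the ring $\gr_\fn\Lambda$ is a commutative polynomial ring over $\FF_p$ in the symbols $\epsilon$ of $p$ and $\xi_{ab}$ of $b_{ab}$.

For a finitely generated $\Lambda$-module $L$, the length of $L/\fn^iL$ is a polynomial in $i$ for large $i$. Its degree is $\dim L$, and its leading coefficient times $(\dim L)!$ is the multiplicity. Multiplicities in a given dimension are additive in exact sequences \cite{LvO}. In particular the cokernel of an injective endomorphism of $L\neq0$ has smaller dimension than $L$. The module $L$ is torsion if and only if $\dim L\leq n^2=\nu+d$. If $pL=0$, then the coinvariants $L_{K_l}$ are killed by all $b_{ab}^{p^l}$, so they have length $O(p^{l\dim L})$. Rees modules are finite over polynomial rings over $\Lambda$, so the Artin--Rees lemma holds for ideals generated by finitely many commuting endomorphisms.

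\begin{lemma}\label{lem:cut}
Let $T$ act on a finitely generated $\Lambda$-module $L$, with $\dim L/\fm_TL\leq\nu$.
\begin{enumerate}
\item[(i)] Every $T$-stable subquotient $L'$ satisfies $\dim L'/\fm_TL'\leq\nu$.
\item[(ii)] We have $\dim L\leq\nu+\dim T$.
\item[(iii)] If $\dim L\leq\nu+i$, there are $y_1,\dots,y_i\in\fm_T$ with $\dim L/(y_1,\dots,y_i)L\leq\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Artin--Rees, $L'/\fm_TL'$ is a subquotient of some $L/\fm_T^cL$.

(ii) Choose $c$ with $\fm_T^cL\subset\fn L$. Then $L/\fn^iL$ is generated over $T/\fm_T^{ci}$ by $O(i^\nu)$ elements.

(iii) There is a finite $T$-stable filtration of $L$ whose graded pieces are torsion free over domains $T/\fp_j$. Choose $y\in\fm_T$ outside those $\fp_j$ which differ from $\fm_T$. The pieces with $\fp_j=\fm_T$ have dimension at most $\nu$ by (i), and $y$ is injective on the others. So $\dim L/yL\leq\max(\nu,\dim L-1)$, and we iterate.
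\end{proof}

For $r\in p^\Q$ with $1/p<r<1$, let $D_r$ be the completion of $\Lambda[1/p]$ for the norm $\|\sum c_\alpha b^\alpha\|_r=\max|c_\alpha|r^{|\alpha|}$, the $b^\alpha$ being ordered monomials. This norm is multiplicative, $\gr D_r=\FF_p[\epsilon^{\pm1}][\xi_{ab}]$, and $D_r$ is flat over $\Lambda$ \cite[Theorem 4.5, Proposition 4.7]{ST}. The same holds for the groups $K\times\Z_p^{g'}$. We have $p^2E_{ab}=\log(1+b_{ab})$ in $D_r$.

Let $z_j$ be the element of the center of $U(\fg)$ that acts on each $V_\ut^\vee$ by the right hand side of \eqref{eq:sen}. It has degree $2j$, and its leading term is the invariant polynomial $C_j(\theta)=\tr\bigwedge^j(\theta^2)$.

\subsection{The main theorems}
Let $\cO[[x_1,\dots,x_g]]$ act on a finitely generated $\Lambda$-module $M$. A power of each $x_i$ maps $M$ into $\fn M$, so has norm less than $1$ on $D_r\otimes_\Lambda M$. Hence every series converging on the open unit polydisc acts on $D_r\otimes_\Lambda M$.

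\begin{thm}\label{thm:GK}
Suppose that $M$ has no $p$-torsion. Suppose that there are such series $f_1,\dots,f_n$ with $z_j=f_j$ on $D_r\otimes_\Lambda M$ for all $r$ close to $1$. Then $\dim M/(p,x_1,\dots,x_g)M\leq\nu$.
\end{thm}

For the second theorem, let $M$ be a finitely generated torsion free $\Lambda$-module with an action of $T$, and let $\Omega\subset M^m$ be a closed $T$-submodule. We write $\omega^{(1)},\dots,\omega^{(m)}$ for the components of $\omega\in\Omega$, and we fix $\omega_0\in\Omega$. For each $y$ in a set $\Sigma$, suppose given the ring of integers $\cO_y$ of a finite extension of $F$, a local $\cO$-algebra map $x_y:T\to\cO_y$, and an $x_y$-linear map $s_y:\Omega\to\cO_y[1/p]$.

\begin{thm}\label{thm:finite}
Assume that $\dim M/\fm_TM\leq\nu$, and that:
\begin{enumerate}
\item[(a)] $\bigcap_y\ker s_y=0$, and $s_y(\omega_0)\neq0$ for all $y$;
\item[(b)] the $\Lambda$-module $M/\sum_i\Lambda\omega_0^{(i)}$ is torsion;
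\item[(c)] each $M\otimes_{T,x_y}\cO_y$ has a quotient $L_y$ without $p$-torsion, with $\dim L_y/pL_y\geq\nu$, such that $s_y(\omega_0)\,\omega^{(i)}=s_y(\omega)\,\omega_0^{(i)}$ in $L_y[1/p]$ for all $\omega\in\Omega$ and all $i$.
\end{enumerate}
Then there is a local map $T_0=\cO[[X_1,\dots,X_d]]\to T$ for which $\Omega$ is a finitely generated torsion free $T_0$-module. For each $\omega\in\Omega$, the function $f_\omega(y)=s_y(\omega)/s_y(\omega_0)$ on $\Sigma$ is a root of a nonzero polynomial with coefficients in $T_0$.
\end{thm}

The rest of the section contains the proofs.

\subsection{Nilpotent pencils}
For a matrix $\theta$ in characteristic $p$, let $\theta^{(q)}$ be the matrix of the $q$-th powers of its entries.

\begin{prop}\label{prop:pencil}
Let $k=\overline\FF_p$. The variety of $\theta\in\Mat_n(k)$ such that $\theta+\epsilon\theta^{(p)}$ is nilpotent for all $\epsilon\in k$ has dimension at most $\nu$.
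\end{prop}
\begin{proof}
Let $E/k$ be a finitely generated field, and let $x\in\Mat_n(E)$ be nilpotent. Choose $h\in\GL(n,E)$ with $h^{-1}xh$ strictly upper triangular, and put
\[ \lambda_x=\tr(x\cdot dh\cdot h^{-1})\in\Omega^1_{E/k}. \]
This is independent of $h$. Indeed, by the Bruhat decomposition another choice is $h'=hbwb'$, with $b,b'$ upper triangular and $w$ a permutation matrix. The difference of the two forms is $\tr(h^{-1}xh\cdot db\,b^{-1})+\tr(h'^{-1}xh'\cdot b'^{-1}db')$, which is zero.

Now take $h^{-1}xh$ in Jordan form, hence constant. For a derivation $D$ of $E/k$ we have $Dx=[u_D,x]$ with $u_D=Dh\cdot h^{-1}$, and $d\lambda_x(D,D')=-\tr(x[u_D,u_{D'}])$. So $-d\lambda_x$ is the pullback, under $D\mapsto Dx$, of the nondegenerate alternating form $\omega_x([u,x],[u',x])=\tr(x[u,u'])$ on $[\fg,x]$.

Next suppose that $x+\epsilon y$ is nilpotent, with $\epsilon$ an indeterminate, and compute $\lambda_{x+\epsilon y}$ with $d\epsilon=0$. A full flag of $E(\epsilon)^n$ is given by a matrix in $\GL(n,E[\epsilon])$, and also by one in $\GL(n,E[\epsilon^{-1}])$. Using both, we see that $\lambda_{x+\epsilon y}$ is a polynomial of degree at most one in $\epsilon$. Specializing these matrices at $\epsilon=0,1,\infty$ gives
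\begin{equation}\label{eq:lin}
\lambda_{x+y}=\lambda_x+\lambda_y.
\end{equation}

Let $Z$ be an irreducible component of our variety. Let $E$ be the function field of $\GL(n)\times Z$, with generic point $(g,\theta)$, and put $x=g\theta g^{-1}$ and $y=g\theta^{(p)}g^{-1}$. By \eqref{eq:lin}, the space
\[ W=\{(Dx,Dy,Dx+Dy)\}\subset[\fg,x]\oplus[\fg,y]\oplus[\fg,x+y] \]
is isotropic for $\omega_x+\omega_y-\omega_{x+y}$. Derivations along $\GL(n)$ show that $W$ surjects onto $[\fg,y]$. Derivations along $Z$ kill $\theta^{(p)}$, so they give a subspace of dimension $\dim Z$ in the kernel of this surjection. As $x$ and $y$ have the same Jordan type,
\[ \dim Z+\dim[\fg,y]\leq\dim W\leq\dim[\fg,y]+\tfrac12\dim[\fg,x+y]. \]
The last term is at most $\nu$.
\end{proof}

\subsection{The fiber at the maximal ideal}

\begin{lemma}\label{lem:symbol}
Let $K'=K\times\Z_p^{g'}$, and let $L$ be a $\Z_p[[K']]$-module without $p$-torsion, generated by $v_1,\dots,v_s$. The following holds for all $r$ close enough to $1$. Let $z\in D_r(K')$ satisfy $zv_i=\sum_j\lambda_{ij}v_j$ in $D_r(K')\otimes L$, with $\|\lambda_{ij}\|_r<\|z\|_r$. Then each coefficient of the symbol of $z$, viewed as a Laurent polynomial in $\epsilon$, kills $\gr(L/pL)$.
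\end{lemma}
\begin{proof}
Choose a resolution $\overline F_2\to\overline F_1\to\overline F_0\to L/pL\to0$ by finite free modules with shifted filtrations whose associated graded complex is exact. Take for $\overline F_0$ a basis $(\mathbf v_i)$ in degree zero mapping to $(v_i)$. As $L$ has no $p$-torsion, this lifts to a resolution $F_2\to F_1\to F_0\to L\to 0$.

Give a basis vector of degree $a$ the norm $r^a$. For $r$ close to $1$, the terms divisible by $p$ in the finitely many matrix entries do not contribute to the graded maps. So $\gr(D_r(K')\otimes F_\bullet)=\gr(\overline F_\bullet)[\epsilon^{\pm1}]$, which is exact in the middle.

Let $w\neq0$ be the image of $w'\in D_r(K')\otimes F_1$. If $\|w'\|_r>\|w\|_r$, exactness allows us to lower the norm of $w'$ by subtracting a boundary. The norms are discrete, so after finitely many steps $\|w'\|_r=\|w\|_r$. Thus the symbol of $w$ lies in the image of $\gr(\overline F_1)[\epsilon^{\pm1}]$. Apply this to $w=z\mathbf v_i-\sum_j\lambda_{ij}\mathbf v_j$.
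\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GK}]
We first enlarge $M$ so that the $f_j$ become bounded. Let $\fa=(x_1,\dots,x_g)$. By Artin--Rees there is $c$ such that $\fa^{s+c}M\cap pM\subset p\fa^sM$ for all $s\geq0$. Let $y_1,\dots,y_{g'}$ be the operators $x^\alpha/p$ on $M[1/p]$ with $|\alpha|=c+1$. Then
\[ M^\sharp=\sum_{s\geq0}p^{-s}\fa^{s(c+1)}M \]
is a finitely generated $\Lambda[y]$-module.

We claim that $M\cap(p,y)M^\sharp\subset(p,\fa)M$. Modulo $pM$, an element on the left is $\sum_{s=1}^Sp^{-s}w_s$ with $w_s\in\fa^{s(c+1)}M$. Since the sum lies in $M$, we have $w_S\in pM$, so $p^{-1}w_S\in\fa^{(S-1)(c+1)+1}M$. The claim follows by induction on $S$.

Let $L$ be the $y$-adic completion of $M^\sharp$. It is a module over $\Lambda[[y]]=\Z_p[[K\times\Z_p^{g'}]]$ without $p$-torsion, generated by generators $v_i$ of $M$. By the claim, $M/(p,\fa)M$ is a quotient of $L/(p,y)L$.

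Write $f_j=\sum a_\alpha x^\alpha$. Then $x^\alpha v_i\in p^{\lfloor|\alpha|/(c+1)\rfloor}L$, and $a_\alpha p^{\lfloor|\alpha|/(c+1)\rfloor}\to0$. So $z_jv_i=f_jv_i$ is the image of an element of $L[1/p]$ which is independent of $r$.

Take $q=p^k$ and $r=p^{-1/q(p-1)}$. Then $\log(1+b_{ab})$ has norm $p^{k-1/(p-1)}$ and symbol $\epsilon^{-k-1}(\epsilon\xi_{ab}^q+\xi_{ab}^{pq})$. These norms tend to infinity with $k$. For large $k$ the terms of lower degree in $z_j$ are therefore negligible, and the symbol of $z_j$ is a power of $\epsilon$ times $C_j(\epsilon\xi^{(q)}+\xi^{(pq)})$. Also $\|z_j\|_r\to\infty$, so Lemma \ref{lem:symbol} applies.

Thus at each point $\theta$ of the support of $\gr(M/(p,\fa)M)$ we have $C_j(\epsilon\theta^{(q)}+\theta^{(pq)})=0$ for all $j$ and all $\epsilon$. Taking $q$-th roots, the pencil spanned by $\theta$ and $\theta^{(p)}$ is nilpotent. Proposition \ref{prop:pencil} finishes the proof.
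\end{proof}

\subsection{Points with a large fiber}
Let $R=\cO[[x_1,\dots,x_g]]$, and let $Q$ be a finitely generated $R\otimes_{\Z_p}\Lambda$-module. Let $\fp\subset R$ be a prime coming from a maximal ideal of $R[1/p]$. Write $\cO_\fp$ for the normalization of $R/\fp$, and $L_\fp$ for the quotient of $Q\otimes_R\cO_\fp$ by its $p$-power torsion. We call $\fp$ \emph{large} if $\dim L_\fp/pL_\fp\geq\nu$.

We use the main theorem of \cite{MS}: \emph{if $I$ is a radical ideal of an excellent regular ring whose minimal primes have height at most $g$, then $I^{(gs)}\subset I^s$ for all $s$.}

\begin{prop}\label{prop:hyp}
Suppose that $Q/(\fm_R,\fn^i)Q$ has length at most $(\mu+o(1))i^\nu/\nu!$. Let $R\to D$ be a local map to a discrete valuation ring with uniformizer $\varpi_D$ and valuation $\val_D$, and put $Q_D=Q\otimes_RD$. Suppose that, for some $a\geq1$, the $\Lambda$-module $\varpi_D^aQ_D/\varpi_D^{a+1}Q_D$ is finitely generated of dimension less than $\nu$. Then some $P\in R$ with $\val_D(P)\leq ga\mu$ lies in every large prime.
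\end{prop}
\begin{proof}
The set of $P$ with $\val_D(P)\leq ga\mu$ is compact. So it suffices to treat a finite set $S$ of large primes. Let $I$ be their intersection. Choose $b_0$ such that $p^{b_0}$ kills the cokernel of $R\to\prod_{\fp\in S}\cO_\fp$, and put $b=b_0+a+1$.

Let $A$ be a presentation matrix of the $R$-module $Q_i=Q/\fn^iQ$, with $r_i\leq(\mu+o(1))i^\nu/\nu!$ rows. Let $j_i$ be the number of cyclic summands of $Q_i\otimes_RD$ of length greater than $a$, possibly infinite. The hypothesis on $Q_D$ gives $j_i=O(i^{\nu-1})$.

Let $\fp\in S$, and write $p^b\cO_\fp=\varpi_\fp^c\cO_\fp$. The number of cyclic summands of $L_\fp/\fn^iL_\fp$ of length at least $c$ over $\cO_\fp$ is
\[ \operatorname{length}L_\fp/(\varpi_\fp^c,\fn^i)L_\fp-\operatorname{length}L_\fp/(\varpi_\fp^{c-1},\fn^i)L_\fp. \]
By additivity of multiplicities, this is asymptotic to $i^\nu/\nu!$ times the multiplicity of $L_\fp/\varpi_\fp L_\fp$ over $\cO_\fp/\varpi_\fp$, a positive integer. So there are integers $w_i=(1+o(1))i^\nu/\nu!$ such that $Q_i\otimes\cO_\fp$ surjects onto $(\cO_\fp/p^b)^{w_i}$ for every $\fp\in S$.

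Hence the image of $A$ over $\cO_\fp$ is congruent modulo $p^b$ to a matrix $A_\fp$ of rank at most $r_i-w_i$. By the choice of $b$, there is a matrix $A'\equiv A\bmod p^{a+1}$ over $R$ whose image over $\cO_\fp$ is $A_\fp$ for all $\fp\in S$.

The matrices $A$ and $A'$ agree modulo $\varpi_D^{a+1}$. So $A'$ has $r_i-j_i$ elementary divisors over $D$ of valuation at most $a$. It therefore has a minor $P_i$ of size $r_i-j_i$ with $\val_D(P_i)\leq ar_i$. On the other hand, over $R_\fp$ the matrix $A'$ is equivalent to the direct sum of an identity matrix of size at most $r_i-w_i$ and a matrix with entries in $\fp$. Thus $P_i\in\fp^{w_i-j_i}R_\fp$ for all $\fp\in S$. These primes have height $g$, so
\[ P_i\in I^{(w_i-j_i)}\subset I^{\lfloor(w_i-j_i)/g\rfloor}. \]
It follows that $\lfloor(w_i-j_i)/g\rfloor\cdot\min_{P\in I}\val_D(P)\leq ar_i$. Since $\nu\geq1$, letting $i\to\infty$ gives $\min_{P\in I}\val_D(P)\leq ga\mu$.
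\end{proof}

\subsection{Proof of the finiteness theorem}

\begin{lemma}\label{lem:baire}
A profinite torsion free module $\Omega$ of finite rank over $T_0=\cO[[X_1,\dots,X_d]]$ is finitely generated.
\end{lemma}
\begin{proof}
Choose a free submodule $\Omega_0$ of the same rank. As $T_0$ is factorial, each ideal $\{t:t\omega\in\Omega_0\}$ has a generator $\delta(\omega)\neq0$. The set $\Omega(j)$ of $\omega$ with $\delta(\omega)\notin\fm_{T_0}^{j+1}$ is closed, being the projection of a compact subset of $T_0\times\Omega$. By Baire's theorem some $\Omega(j)$ contains a coset of an open submodule $\Omega'$. Then $\Omega'\subset\Omega(2j)$.

Choose $\omega_1\in\Omega'$ such that $\delta(\omega_1)$ has maximal order. For $\omega\in\Omega'$, let $t$ be the product of the primes dividing $\delta(\omega_1)$ whose exponent in $\delta(\omega_1)$ is at least their exponent in $\delta(\omega)$. Then $\delta(\omega_1+t\omega)$ is the least common multiple of $\delta(\omega_1)$ and $\delta(\omega)$. By maximality $\delta(\omega)$ divides $\delta(\omega_1)$. So $\Omega'\subset\delta(\omega_1)^{-1}\Omega_0$, and $\Omega/\Omega'$ is finite.
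\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Lemma \ref{lem:cut}(iii), applied to $M/\varpi M$, gives a map $T_0\to T$ with $\dim M/\fm_{T_0}M\leq\nu$. If $0\neq t\in T_0$, the kernel of $t$ on $M$ has dimension at most $\nu+d$ by Lemma \ref{lem:cut}(i),(ii). It is thus a torsion $\Lambda$-module, hence zero. So $M$ and $\Omega$ are torsion free over $T_0$.

Put $M_0=\sum_iT_0\Lambda\omega_0^{(i)}$. By (b) and Lemma \ref{lem:cut}(iii), the quotient of $M/M_0$ by suitable $y_1,\dots,y_d\in\fm_{T_0}$ has dimension at most $\nu$. The ring $T_0/(y_1,\dots,y_d)$ has positive dimension. Let $D$ be the normalization of a one-dimensional integral quotient of it. This is a discrete valuation ring, finite over $T_0$.

Let $R=T_0[[X,Y]]$, and map it to $D$ by $X\mapsto0$ and $Y\mapsto\varpi_D$. For $\omega\in\Omega$, set
\[ Q=(R\otimes_{T_0}M)\Big/\sum_iR\Lambda\big(X\omega^{(i)}-Y\omega_0^{(i)}\big). \]
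Both $Q/\fm_RQ=M/\fm_{T_0}M$ and $Q_D$ are independent of $\omega$. The module $Q_D$ is an extension of $D\otimes(M/M_0)$ by a quotient of $(D/\varpi_D)\otimes M_0$, so it has dimension at most $\nu$. Choose $a\geq 1$ such that $\varpi_D^a$ kills its $\varpi_D$-power torsion. Then $\varpi_D$ is injective on $\varpi_D^aQ_D$, and the cokernel has dimension less than $\nu$. Proposition \ref{prop:hyp} gives $P\in R$, lying in every large prime, with $\val_D(P)\leq\delta$ for a constant $\delta$ independent of $\omega$.

Let $y\in\Sigma$, and let $z\in\Z_p$ be sufficiently small. By (c), the point of $R$ given by $x_y$, $X\mapsto zs_y(\omega_0)$ and $Y\mapsto zs_y(\omega)$ is large. Varying $z$, we see that each homogeneous component $P_s\in T_0[X,Y]$ of $P$ vanishes at $(x_y,s_y(\omega_0),s_y(\omega))$. Since $\val_D(P)\leq\delta$, some $P_s$ with $s\leq\delta$ is nonzero. So $f_\omega$ is a root of the nonzero polynomial $P_s(1,Y)$, of degree at most $\delta$.

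By (a), the map $\omega\mapsto f_\omega$ embeds $\Omega$ in the reduced algebra $\operatorname{Frac}(T_0)\otimes_{T_0}\prod_{y\in\Sigma}\Qb$. Finitely many $f_\omega$ generate a finite \'etale algebra over $\operatorname{Frac}(T_0)$. By the primitive element theorem it is generated by a $\Z$-linear combination of them, which is again of the form $f_\omega$. So it has dimension at most $\delta$. Hence $\Omega$ has rank at most $\delta$, and Lemma \ref{lem:baire} applies.
\end{proof}

\section{$p$-adic $L$-functions}

We construct $\cL$ by the doubling method, and check the hypotheses of the previous section. The sections of the Eisenstein series away from $p$, and their zeta integrals, are those of \cite{LR}. At $p$ we replace the nebentypus by an arbitrary function on $H$.

\subsection{The Eisenstein measure}
Let $\kappa=x^k\chi$ with $n+1\leq k\leq t_n$ and $\kappa(-1)=\phi(-1)$. Let $\Psi$ be a locally constant function on $H$, extended by zero to $\Mat_n(\Q_p)$. Consider the Siegel Eisenstein series on $\Sp(4n)$, at $s=\frac{2n+1}2-k$, whose sections away from $p$ are those of \cite[Table 1]{LR} for the Borel subgroup and the weight $\ut$. At $p$ take the big cell section attached to the Schwartz function $\alpha$ with Fourier transform
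\[ \widehat\alpha(\beta)=\mathbf 1_{p^2\Sym(n,\Z_p)}(\beta_1)\,\mathbf 1_{\Sym(n,\Z_p)}(\beta_2)\,\Psi(2\beta_0)\,\chi^{-1}(\det2\beta_0),\qquad\beta=\begin{pmatrix}\beta_1&\beta_0\\\tp\beta_0&\beta_2\end{pmatrix}. \]
Let $E_{\kappa,\ut,\Psi}$ be its restriction to $\Sp(2n)\times\Sp(2n)$, normalized as in \cite[\S2.4.7]{LR}. In each variable it is nearly holomorphic of weight $\ut$ and of some level $\Gamma(N)\cap\Gamma_1(p^l)$.

Put $\Delta_\ut(a)=\det(a)^{t_n}\prod_{i<n}\det(a_i)^{t_i-t_{i+1}}$, where $a_i$ is the upper left $i\times i$ block of $a$. By \cite[Proposition 2.4.1]{LR}, the $q$-expansion of $E_{\kappa,\ut,\Psi}$ is
\begin{equation}\label{eq:qexp}
\sum_\beta c_\beta(\kappa)\,(\Delta_\ut\Psi)(2\beta_0)\,q^{\beta_1}q^{\beta_2}.
\end{equation}
(The invariance imposed there on $\widehat\alpha$ only serves to fix the level.) The sum is over positive definite $\beta\in N^{-1}\Sym(2n,\Z)^*$ with $p^2\mid\beta_1$ and $2\beta_0\in H$, and
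\[ c_\beta(\kappa)=\zeta_\beta\,\kappa(\det2\beta_0)^{-1}\,L^{Np\infty}(n+1-k,\phi\chi\lambda_\beta)\prod_{\ell\nmid Np}g_{\beta,\ell}\big(\phi(\ell)\kappa(\ell)\ell^{-2n-1}\big). \]
Here $\zeta_\beta\in\cO^\times$ is independent of $\kappa$, the character $\lambda_\beta$ is quadratic with $\lambda_\beta(p)=1$, and the $g_{\beta,\ell}$ are integral polynomials, almost all equal to $1$. Since $\phi\lambda_\beta\neq1$, the Kubota--Leopoldt measure gives an $\cO$-valued measure $\mu_\beta$ on $\Z_p^\times$ with $\int\kappa\,d\mu_\beta=c_\beta(\kappa)$, which vanishes on characters of the other parity.

For continuous functions $f:\Z_p^\times\to\cO$ and $\Phi:H\to\cO$, put
\[ \cE(f,\Phi)=\sum_\beta\Big(\int f\,d\mu_\beta\Big)\Phi(2\beta_0)\,q^{\beta_1}q^{\beta_2}. \]

\begin{prop}\label{prop:eis}
We have $\cE(f,\Phi)\in\cV\widehat\otimes\cV$, and $(a_1,a_2)\cE(f,\Phi)=\cE(f,\Phi(\tp a_1\,\cdot\,a_2))$ for $a_1,a_2\in H$.
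\end{prop}
\begin{proof}
By (V1), $\cV\widehat\otimes\cV$ is closed and saturated in the module of $q$-expansions. By density it suffices to take $f=x^{n+1}\chi$ and $\Phi=\det^{n+1}\Psi$. Then the first claim follows from \eqref{eq:qexp}. With $A=\mathrm{diag}(a_1,a_2)$, right translation by $(m(a_1),m(a_2))$ replaces $\widehat\alpha(\beta)$ by $\chi(\det A)\widehat\alpha(\tp A\beta A)$. So it replaces $\Psi$ by $\Psi(\tp a_1\,\cdot\,a_2)$, and (V3) gives the second claim.
\end{proof}

\subsection{The zeta integral at $p$}

\begin{lemma}\label{lem:nonzero}
For $\pi\in\cA$, we have $L^*(\pi,\kappa)\neq0$ for all but finitely many critical $\kappa$ with $k=n+1$.
\end{lemma}
\begin{proof}
The transfer of $\pi$ to $\GL(2n+1)$ \cite{Art} is cuspidal, since $\rb$ is irreducible. By \cite{JS} and the functional equation, its completed twisted $L$-functions do not vanish at $s=0$. The archimedean factor is finite at a critical point. For each $\ell\mid N$, only finitely many $\chi$ take a given value at $\ell$. So for almost all $\chi$ the Euler factors at $Np$ are finite at $0$, and the factor $\gamma_p$ has no zero or pole.
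\end{proof}

\begin{prop}\label{prop:zeta}
For each $\pi\in\cA$ there is a linear map $\Psi\mapsto B_\pi(\Psi)\in\pi\otimes\pi$, independent of $\kappa$, such that
\[ (e_\rb\otimes e_\rb)E_{\kappa,\ut,\Psi}=\sum_{\pi\in\cA\text{ of weight }\ut}L^*(\pi,\kappa)\,B_\pi(\Psi). \]
The tensor $B_\pi(\Psi)$ vanishes if the operator $\sigma_\pi(\Psi)=\int_H\Psi(\tp a)\sigma_\pi(a)^{-1}da$ does, and its rank is at least that of $\sigma_\pi(\Psi)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:classical} and the doubling formula \cite[Theorem 2.2.1]{LR}, the left hand side lies in $\bigoplus_\pi\pi\otimes\pi$. Its $\pi$-component is determined by its pairings with $\overline\varphi_1\otimes\varphi_2^\vartheta$, where $\varphi_1,\varphi_2\in\pi$ are factorizable holomorphic forms of tame level $N$ and $\vartheta$ is the MVW involution. Such a pairing is $L^{Np\infty}(s+\frac12,\pi\times\phi\chi)$ times local zeta integrals. By \cite[Table 1, Proposition 2.7.1]{LR}, the normalizing factor and the integrals at $N\infty$ contribute $\chi(-1)^nE_\infty(n+1-k,\pi\times\phi\chi)$ times the natural pairing, up to a nonzero constant independent of $\kappa$.

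It remains to compute the integral at $p$, which we do for $\operatorname{Re}s\gg0$. Put $\eta=\phi_p\chi_p$. Let $\tilde v$ and $v$ be the components at $p$ of $\overline\varphi_1$ and $\varphi_2$, and let $\alpha_0$ be the factor of $\alpha$ in the off-diagonal block. We write $\doteq$ for equality up to a nonzero constant depending only on $n$ and $p$.

As in \cite[\S2.8]{LR}, the function on $\Sp(2n,\Q_p)$ which enters the zeta integral is supported on the elements $n^-(y)m(a^{-1})n^+(x)$ with $y\in\Sym(n,\Z_p)$ and $x\in p^{-2}\Sym(n,\Z_p)$. Up to a constant, its value there is $\eta(\det(-a))|\det a|^{s+n+1/2}\alpha_0(-a)$. The Haar measure is $|\det a|^{-n-1}dy\,da\,dx$. For $b,b'\geq1$, applying $U_p^b\otimes U_p^{b'}$ to the Eisenstein series multiplies the integral by $p^{(b+b')\sum t_i}$ and replaces $\tilde v$ and $v$ by $m(p^{-b})\av^+\tilde v$ and $m(p^{b'})\av^-v$. These vectors are fixed by all $n^+(x)$ and all $n^-(y)$ respectively. So the integral becomes
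\[ Z_{b,b'}\doteq p^{(b+b')\sum t_i}\int_{\GL(n,\Q_p)}\alpha_0(-a)\,\eta(\det(-a))\,|\det a|^{s-\frac12}\,\big\langle\av^+\tilde v,\,m(p^{b+b'}a)\av^-v\big\rangle\,da. \]

Let $j^-$ be the projection of $\tilde\pi_p$ to its Jacquet module for the opposite parabolic. By Casselman's formula \cite[Theorem 4.3.3]{Cas} and the Cartan decomposition,
\[ \langle\av^+\tilde v,m(a)\av^-v\rangle=|\det a|^{\frac{n+1}2}\langle j^-\av^+\tilde v,\,J(a)\,j\,\av^-v\rangle \]
for all invertible $a\in p^c\Mat_n(\Z_p)$, if $c$ is large. The support of $\alpha_0$ is compact, so for $b$ large
\[ Z_{b,b'}\doteq\chi(-1)^n\int_{\GL(n,\Q_p)}\alpha_0(-a)\,\eta(\det a)\,|\det a|^{s+\frac n2}\,\big\langle j^-\av^+\tilde v,\,J(a)u^{b+b'}j\,\av^-v\big\rangle\,da. \]

Choose a polynomial $P$, divisible by a large power of the variable, such that $P(U_p)=e$ on the finite dimensional space of forms at hand and $P(u)$ is the projection $\mathrm{pr}:J\to\sigma_\pi$. Then applying $e\otimes e$ replaces $u^{b+b'}$ by $\mathrm{pr}$. We are left with a Godement--Jacquet integral at $s+\frac12$ for the irreducible representation $\sigma_\pi\otimes\eta$. The Fourier transform of $a\mapsto\alpha_0(-a)$ is $a\mapsto\Psi(\tp a)\chi^{-1}(\det a)$, and $\eta^{-1}=\chi$ on $\Z_p^\times$. By the local functional equation \cite{GJ}, the result is
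\[ \chi(-1)^n\,\gamma_p(s+\tfrac12,\sigma_\pi\otimes\eta)^{-1}\,\big\langle j^-\av^+\tilde v,\,\sigma_\pi(\Psi)\,\mathrm{pr}\,j\,\av^-v\big\rangle. \]

The two signs $\chi(-1)^n$ cancel, and the last pairing is independent of $\kappa$. In view of Lemma \ref{lem:nonzero}, this defines $B_\pi(\Psi)$. Finally, $j^-\av^+$ and $j\,\av^-$ are surjective by Jacquet's lemma, and the pairing of Jacquet modules is perfect. This gives the assertion on ranks.
\end{proof}

\subsection{The module $\Omega$}\label{sec:omega}
Let $\cP$ be the module of $\cO$-linear maps $C(H,\cO)\to\cW\widehat\otimes\cW$ which are $H\times H$-equivariant as in Proposition \ref{prop:eis}. Let $\cN$ be the module of $\cO$-linear maps $C(H,\cO)\to\cW$ which are equivariant for the first factor $H$. The second factor acts on $\cN$. Hecke operators act on $\cN$ and $\cP$ through the first copy of $\cW$. By duality,
\[ \cN=\Hom_{\cO[[H]]}(\cW^*,\cO[[H]]),\qquad\cP=\Hom_{\cO[[H]]}(\cW^*,\cN). \]

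Choose generators $\mu_1,\dots,\mu_m$ of the $\Lambda$-module $\cW^*$. They give closed embeddings $\cN\subset\cO[[H]]^m$ and $\cP\subset\cN^m$, with $\omega^{(i)}=(1\otimes\mu_i)\omega$. In particular $\cN$ is a finitely generated torsion free $\Lambda$-module. Restriction to a finite dimensional $H\times H$-stable space of functions maps $\cN$ and $\cP$ continuously to finite dimensional spaces.

Define the $\cP$-valued measure $\cL$ by
\[ \Big(\int f\,d\cL\Big)(\Phi)=(e_\rb\otimes e_\rb)\,\cE(f,\Phi). \]
Let $\Omega\subset\cP$ be the closed Hecke submodule generated by its values. Let $M\subset\cN$ be the $\Lambda$-module generated by the components of the elements of $\Omega$.

\begin{prop}\label{prop:spec}\leavevmode
\begin{enumerate}
\item[(i)] There are nonzero continuous maps $s_\pi:\Omega\to\Qb$, linear with respect to the Hecke eigenvalues of $\pi$, such that $\omega(\Delta_\ut\Psi)=\sum_\pi s_\pi(\omega)B_\pi(\Psi)$, the sum being over $\pi\in\cA$ of weight $\ut$. If $\kappa$ is critical for $\pi$, then $s_\pi(\int\kappa\,d\cL)=L^*(\pi,\kappa)$.
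\item[(ii)] If $s_\pi(\omega)=0$ for all $\pi$ of scalar weight $n+1$ with $\sigma_\pi$ supercuspidal, then $\omega=0$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Fix $\ut$ and $l$. Consider the $\omega\in\cP$ for which $\Psi\mapsto\omega(\Delta_\ut\Psi)$, on functions on $H/K_l$, is a linear combination of the $B_\pi$. This is a closed linear condition, stable under Hecke operators. By Proposition \ref{prop:zeta} it holds for $\int x^{n+1}\chi\,d\cL$ for every $\chi$. The functions $x^{n+1}\chi$ span a dense subspace, so it holds on $\Omega$. The $B_\pi$ are nonzero with values in independent spaces, so the coefficients $s_\pi(\omega)$ are well defined. The remaining claims follow from Proposition \ref{prop:zeta} and Lemma \ref{lem:nonzero}.

(ii) Suppose that $\omega\neq0$. Dividing by a power of $\varpi$, we get $\omega'\in\cP$ which is nonzero modulo $\varpi$ on the characteristic function of some coset $aK_l$, with $l\geq1$. Let $\Psi$ be supported on this coset, with $\Psi(ak)=\psi_\theta(k)$ as in Lemma \ref{lem:smooth}(ii). Then $B_\pi(\Psi)=0$ unless $\sigma_\pi$ is supercuspidal, so $\omega'(\det^{n+1}\Psi)=0$. But modulo the maximal ideal of $\overline\Z_p$, the function $\det^{n+1}\Psi$ is a unit multiple of that characteristic function. This is a contradiction.
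\end{proof}

It follows that the Hecke operators act on $\Omega$ and on $M$ through $\T$, and that $\T$ acts faithfully on $\Omega$. It also follows that the points $x_\pi$ in (ii) are Zariski dense in $\operatorname{Spec}\T$.

\begin{prop}\label{prop:small}
We have $\dim M/\fm M\leq\nu$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:GK}, it suffices to show that $z_j=f_j$ on $D_r\otimes M$ for $r>p^{-1/(p-1)}$, with $f_j$ as in \eqref{eq:sen}. By flatness, $D_r\otimes M\subset D_r\otimes\cO[[H]]^m$. Mahler expansions embed $D_r\otimes\cO[[H]]$ in the continuous dual of the space of functions on $H$ that are rigid analytic on each coset of $K$.

In this space the products of $\det^{n+1}$, a polynomial and a function on $H/K$ span a dense subspace. It is the sum over $\ut$ of the spaces $\cC_\ut$ spanned by the $H\times H$-translates of the $\Delta_\ut\Psi$, with $\Psi$ a function on $H/K$. So it suffices to compare $z_j$ and $f_j$ on the restrictions of the elements of $M$ to $\cC_\ut$. On these, $K$ acts through copies of $V_\ut^\vee$. By Proposition \ref{prop:spec}(i), $\T$ acts semisimply, through the $x_\pi$ with $\pi$ of weight $\ut$. Hence $z_j$ and $f_j$ both act by the scalar \eqref{eq:sen}.
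\end{proof}

\subsection{The $p$-adic $L$-function and its interpolation property}

\begin{thm}\label{thm:main}\leavevmode
\begin{enumerate}
\item[(i)] The algebra $\T$ is finite and torsion free over $T_0=\cO[[X_1,\dots,X_d]]$.
\item[(ii)] The $\T$-module $\Omega$ is finitely generated, and $s_\pi(\int\kappa\,d\cL)=L^*(\pi,\kappa)$ for all $\pi\in\cA$ and all critical $\kappa$.
\item[(iii)] There are a finite reduced $\T$-algebra $A\supset\T$, an $A$-valued measure $\cL_A$ and a nonzero $h\in T_0$ such that each $\pi$ with $\sigma_\pi$ generic has a point $\tilde x_\pi:A\to\Qb$ above $x_\pi$ with $\tilde x_\pi(\int\kappa\,d\cL_A)=C_\pi L^*(\pi,\kappa)$ for all critical $\kappa$. Here $C_\pi\neq0$ if $x_\pi(h)\neq0$.
\end{enumerate}
\end{thm}
\begin{proof}
We apply Theorem \ref{thm:finite} with $T=\T$, and with $\Sigma$ the set of $\pi\in\cA$ for which $\sigma_\pi$ is generic. The bound on $M/\fm M$ is Proposition \ref{prop:small}. Each $s_\pi$ factors through a finite dimensional $F$-vector space. So we can choose $\cO_\pi$ such that $\cO_\pi[1/p]$ contains the values of $x_\pi$ and $s_\pi$.

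\emph{Condition} (a). Each $\ker s_\pi$ is a closed subgroup of infinite index in the compact group $\Omega$, and $\cA$ is countable. By Baire's theorem there is $\omega_0$ with $s_\pi(\omega_0)\neq0$ for all $\pi\in\cA$. Supercuspidal representations are generic, so Proposition \ref{prop:spec}(ii) gives the rest.

\emph{Condition} (b). The module $M'=\sum_i\Lambda\omega_0^{(i)}$ consists of the $(1\otimes\mu)\omega_0$ with $\mu\in\cW^*$. Restrict the elements of $\cN$ to the functions $\det^{n+1}\Psi$ with $\Psi$ a function on $H/K_l$. The restriction of $(1\otimes\mu)\omega$ is $\sum_\pi s_\pi(\omega)(1\otimes\mu)B_\pi$. The $\mu$ span the dual of any finite dimensional subspace of $\cW\otimes\Qb$, and all $s_\pi(\omega_0)$ are nonzero. Hence the $\Qb$-span of the restrictions of $M'$ contains every $(1\otimes\mu)B_\pi$. After a twist by a power of $\det$, the images of $M$ and $M'$ in the $K_l$-coinvariants of $\cO[[H]]^m$ therefore have the same rank.

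By a theorem of Harris \cite{Har}, a finitely generated $\Lambda$-module $L$ satisfies
\[ \rk_{\Z_p}L_{K_l}=(\rk_\Lambda L+o(1))\,[K:K_l]. \]
Applying this to the twists of $\cO[[H]]^m/M$ and $\cO[[H]]^m/M'$ gives $\rk_\Lambda M=\rk_\Lambda M'$.

\emph{Condition} (c). Let $\pi\in\Sigma$ have weight $\ut$. Let $\cC(l)$ be the span of the right translates of the $\Delta_\ut\Psi$, with $\Psi$ a function on $H/K_l$. On $\cC(l)$ the elements of $M$ take values in holomorphic cusp forms of weight $\ut$. Projecting to $\pi$ gives $K$-equivariant maps
\[ M\otimes_{\T,x_\pi}\cO_\pi\longrightarrow\Hom(\cC(l),\pi). \]
Let $W_l$ be the image, and let $L_\pi$ be the image in the product over all $l$. It has no $p$-torsion. By Proposition \ref{prop:spec}(i), the image of $(1\otimes\mu)\omega$ is $s_\pi(\omega)$ times an element depending only on $\mu$. This gives the relation in (c).

Taking for $\Psi$ the characteristic function of $K_l$, Proposition \ref{prop:zeta} shows that $\rk_{\cO_\pi}W_l\geq\dim\sigma_\pi^{K_l}$. The group $K_l$ acts on $W_l[1/p]$ through copies of $V_\ut^\vee$. Let $V$ be a lattice in $V_\ut$ on which $K$ acts trivially modulo $p$. Then $(L_\pi\otimes V)_{K_l}$ has rank at least $\dim\sigma_\pi^{K_l}/\dim V_\ut$, and its reduction modulo $p$ is $(L_\pi/pL_\pi)_{K_l}\otimes V$. By Lemma \ref{lem:smooth}(i), $(L_\pi/pL_\pi)_{K_l}$ has length $\gg p^{l\nu}$. Hence $\dim L_\pi/pL_\pi\geq\nu$.

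Theorem \ref{thm:finite} now shows that $\Omega$ is finitely generated and torsion free over $T_0$. With Proposition \ref{prop:spec}(i) this proves (ii). Since $\T$ embeds in $\operatorname{End}_{T_0}(\Omega)$, it also proves (i).

For (iii), choose generators $\omega_1,\dots,\omega_s$ of $\Omega$. Each $f_{\omega_i}$ is a root of a nonzero polynomial over $T_0$. These polynomials are not constant, because $\T$ embeds in $\prod_{\pi\in\Sigma}\Qb$. Let $h$ be the product of their leading coefficients. The $hf_{\omega_i}$ are integral over $T_0$, so
\[ A=\T[hf_{\omega_1},\dots,hf_{\omega_s}]\subset\prod_{\pi\in\Sigma}\Qb \]
is finite over $\T$ and reduced. Let $\tilde x_\pi$ be the projection to the factor $\pi$, and let $\cL_A$ be the image of $\cL$ under $\omega\mapsto hf_\omega$. The interpolation formula holds with $C_\pi=x_\pi(h)/s_\pi(\omega_0)$.
\end{proof}

The integrals of $x^{n+1}$ times locally constant functions generate a dense submodule of $\Omega$. Since $\Omega$ is finitely generated, this submodule is closed, hence equal to $\Omega$. This gives the linear relations among critical values stated in the introduction.

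\subsection{Zeros and trivial zeros}
The measure $s_\pi\circ\cL$ is the cyclotomic $p$-adic $L$-function of $\pi$. We regard it as an analytic function on the characters $\kappa$ with $\kappa(-1)=\phi(-1)$.

\begin{cor}\label{cor:zeros}
There is an integer $B$, depending only on $n,p,N,\phi$ and $\rb$, such that the $p$-adic $L$-function of every $\pi\in\cA$ has at most $B$ zeros, counted with multiplicity. If $\phi(p)=1$ and $\phi(-1)=(-1)^{n+1}$, then $\cL$ vanishes at $\kappa=x^{n+1}$, and for every $\pi\in\cA$ this trivial zero has order between $1$ and $B$.
\end{cor}
\begin{proof}
On each disc of characters, write the Mellin transform of $\cL$ as $\sum_ia_iS^i\in\Omega[[S]]$. As $\Omega$ is Noetherian, the submodule generated by all the $a_i$ is generated by $a_0,\dots,a_b$ for some $b$. Then $\max_i|s_\pi(a_i)|$ is attained for some $i\leq b$, and it is nonzero by Lemma \ref{lem:nonzero}. By Weierstrass preparation there are at most $b$ zeros in the disc.

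Under the last hypothesis, every $c_\beta(x^{n+1})$ contains the factor $1-\phi\lambda_\beta(p)=0$, as observed in \cite[\S3.3]{LR}.
\end{proof}

\end{document}
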